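\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\va}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Small-mass regularity for the Liouville equation]{Small-mass regularity and the singular set of stationary weak solutions of the Liouville equation}
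\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a stationary weak solution of $-\Delta u=e^u$ in dimension $n\geq3$ is smooth wherever the scaled integral of $e^u$ lies below a dimensional threshold. No bound on the Dirichlet energy is assumed. This answers a question of Fu, Wang, Wang and Wu [arXiv:2609.26026], who expected the opposite answer. We also prove that every stationary weak solution satisfies a Morrey estimate, that its singular set is $(n-3)$-rectifiable with locally finite measure, and that its gradient is locally in weak $L^3$. The dimension and the exponent are sharp.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main results}
Let $\Omega\subset\R^n$ be open, with $n\geq3$. We study the equation
\begin{equation}\label{eq:L}
 -\Delta u=e^u\quad\text{in }\Omega.
\end{equation}
By a weak solution we mean a distributional solution with $u\in H^1_{\rm loc}(\Omega)$ and $e^u\in L^1_{\rm loc}(\Omega)$. It is stationary when
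\begin{equation}\label{eq:S}
 \dv\bigl(\cT(\nabla u)+e^uI\bigr)=0\quad\text{in }\mathcal D'(\Omega),
 \qquad\text{where }\cT(p)=p\otimes p-\tfrac12|p|^2I.
\end{equation}
The singular set $\Sing(u)$ is the complement of the largest open set on which $u$ is smooth. The two scale-invariant quantities of the problem are the mass and the Dirichlet energy,
\[
 M(x,r)=r^{2-n}\int_{B_r(x)}e^u,\qquad D(x,r)=r^{2-n}\int_{B_r(x)}|\nabla u|^2.
\]

In the plane, Br\'ezis and Merle \cite{BM} showed that small mass gives an interior upper bound for $u$. In dimension three, Da Lio \cite{DaLio} and Da Lio and Hyder \cite{DH} proved that a stationary solution is regular where $M+D$ is small. Fu, Wang, Wang and Wu \cite[Theorem~1.1]{FWWW} extended this to all dimensions and deduced that $\cH^{n-2}(\Sing(u))=0$. They also showed that small mass suffices if the threshold is allowed to depend on a bound for $D$. In \cite[Question~6.12]{FWWW} they asked whether this dependence can be dropped, and they expected that it cannot. Our main theorem shows that it can.

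\begin{thm}[Small-mass regularity]\label{thm:mass}
Let $n\geq3$. There exist $\delta_n>0$ and $C_n<\infty$ with the following property. If $u$ is a stationary weak solution in $B_2$ and $\int_{B_2}e^u\leq\delta_n$, then $u$ is smooth in $B_1$ and
\[
 \sup_{B_1}e^u\leq C_n\int_{B_2}e^u\dd x.
\]
\end{thm}

The finer results of \cite{DH,FWWW}, including the bound $\dim_{\cH}\Sing(u)\leq n-3$, assume that $D(x,r)$ is bounded uniformly in $x$ and $r$. We show that this Morrey bound always holds locally, and we then obtain the optimal size of the singular set.

\begin{thm}[Morrey estimate]\label{thm:morrey}
Every stationary weak solution $u\in H^1(B_2)$ satisfies
\[
 D(x,r)+M(x,r)\leq C_n\Bigl(1+\int_{B_2}|\nabla u|^2\Bigr)\qquad(x\in B_1,\ 0<r\leq\tfrac14).
\]
\end{thm}

\begin{thm}[Optimal partial regularity]\label{thm:sing}
Let $u$ be a stationary weak solution in $B_2$ with $\int_{B_2}|\nabla u|^2\leq\Lambda$. There is $C=C(n,\Lambda)$ such that the following hold.
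\begin{enumerate}
\item The set $\Sing(u)$ is countably $(n-3)$-rectifiable. For $0<r<1$, the $r$-neighborhood of $\Sing(u)\cap B_1$ has volume at most $Cr^3$. In particular $\cH^{n-3}(\Sing(u)\cap B_1)\leq C$.
\item For every $\lambda>0$, $\bigl|\{x\in B_1:|\nabla u|+e^{u/2}>\lambda\}\bigr|\leq C\lambda^{-3}$.
\item At every singular point $x$, $\lim_{r\downarrow0}M(x,r)=2|\mathbb S^{n-1}|$.
\end{enumerate}
\end{thm}

\begin{rem}
We add four comments.
\begin{enumerate}
\item The function $u(y,z)=\log2-2\log|y|$ on $\R^3\times\R^{n-3}$ is a stationary weak solution \cite[Section~5]{FWWW}. Its singular set is an $(n-3)$-plane, and $\nabla u\notin L^3_{\rm loc}$. So Theorem~\ref{thm:sing} is sharp.
\item For $n=3$ the singular set is always discrete. Without a Morrey assumption, the previous bound was $\cH^1(\Sing(u))=0$.
\item By Theorem~\ref{thm:morrey}, the Morrey hypothesis can be deleted from \cite[Theorem~1.4]{DH} and from \cite[Theorems~6.7, 6.9 and~6.10]{FWWW}. Our proofs do not use the regularity theorems of those papers.
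\item The constant $\delta_n$ comes from a contradiction argument, and we do not determine its best value. The best threshold in the limit $r\downarrow0$ is given by Theorem~\ref{thm:sing}(3).
\end{enumerate}
\end{rem}

\subsection{Difficulties and strategies}
Equation \eqref{eq:L} has a monotone quantity, see \cite[Section~4.1]{DH} and \cite[Proposition~6.8]{FWWW}. We use a weighted version of it,
\[
 \Theta=\tfrac12d-m-2L.
\]
Here $d$ and $m$ are weighted forms of $D$ and $M$, and $-L$ is an average of $u+2\log r$. The difficulty is that $\Theta$ has no sign, and $d$ and $L$ may be large together.

Two facts overcome this. First, $u$ is bounded above wherever $\Theta$ is very negative (Proposition~\ref{prop:eps}). Second, a solution cannot be both almost homogeneous and almost invariant in $n-2$ directions, however large its energy is (Lemma~\ref{lem:gap}). The counting argument of Cheeger and Naber \cite{CN} then gives an $L^{5/4}$ bound for $e^u$ that is exponential in $\Theta$ but only polynomial in $D$. This is enough to bound $L$ on the scales where $\Theta$ is not very negative, and Theorem~\ref{thm:morrey} follows.

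The closest precedent for this part is the work of Yang and Zhao \cite{YZ} on $(-\Delta)^{1/2}u=e^u$ in the plane. They too derive a Morrey bound from an exclusion lemma, a count over scales and an $L^p$ estimate. The transverse variation in Lemma~\ref{lem:gap} appears in that setting in \cite[Lemma~3.2]{YZ}. Their small-mass threshold depends on the energy. Theorem~\ref{thm:sing} is proved by the method of Naber and Valtorta \cite{NV}, which was applied to power nonlinearities in \cite{FWZ}.

Theorem~\ref{thm:mass} needs further ideas. Write $u=h+v$, where $v$ is the Newtonian potential of $e^u$. Small mass makes $\ell=-h(0)$ large. The solution is regular if the energy of $v$ is small compared with $\ell$, in analogy with $\eta$-compactness for Ginzburg--Landau vortices \cite{LR}. Small mass also makes the energy of $v$ on a compact set a small fraction of its energy on a neighborhood, up to an error $o(\ell)$. We therefore need one pair of sets on which the energy is doubling.

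To find this pair, we rewrite \eqref{eq:S} with a positive semidefinite stress, so that the energy behaves like a stationary $(n-2)$-dimensional varifold. We then test with a barrier adapted to the concentration set. The barrier comes from a contact argument of the kind used by Santilli \cite{Sa} for the $(m,h)$-sets of White \cite{Wh}.

\subsection{Organization of this paper}
Section~\ref{sec:pre} contains the monotonicity formula and the gap lemma. Theorem~\ref{thm:morrey} is proved in Section~\ref{sec:morrey}, Theorem~\ref{thm:mass} in Section~\ref{sec:mass}, and Theorem~\ref{thm:sing} in Section~\ref{sec:sing}. Section~\ref{sec:blow} gives two consequences for sequences of solutions.

\subsection{Notations and conventions}
\begin{itemize}
\item We put $s=n-2$ and $k=n-3$. Balls are open, and $B_r=B_r(0)$.
\item The letter $u$ denotes a stationary weak solution in $\Omega$. The rescaling $u_{x,r}(y)=u(x+ry)+2\log r$ is again one.
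\item Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.
\item For a plane $V$, $\nabla_Vu$ is the component of $\nabla u$ parallel to $V$. Points $x_0,\dots,x_l$ are \emph{$t$-independent} if each $x_i$ with $i\geq1$ has distance at least $t$ from the affine span of its predecessors.
\item Both \eqref{eq:L} and \eqref{eq:S} admit compactly supported Lipschitz test functions. By truncation and monotone convergence, \eqref{eq:L} may also be tested with $\chi u$, where $\chi\geq0$ is such a function.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{A weighted monotonicity formula}
Let $\phi(y)=c_n(1-|y|^2)_+$, normalized by $\int\phi=1$, and let $\zeta(y)=\frac{c_n}{4}(1-|y|^2)_+^2$. Then $\nabla\zeta=-\phi y$ and $\phi^2=4c_n\zeta$. For $B_r(x)\subset\subset\Omega$ and $U=u_{x,r}$, define the following functions of $(x,r)$:
\begin{gather*}
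 d=\int\zeta|\nabla U|^2,\qquad m=\int\zeta e^U,\qquad L=-\int\phi U,\\
 \Theta=\tfrac12d-m-2L,\qquad q=\int\phi\,(y\cdot\nabla U+2)^2.
\end{gather*}
We also set $F_x(p)=(p-x)\cdot\nabla u(p)+2$. This function is affine in $x$, and
\[
 q(x,r)=r^{-n}\int\phi\Bigl(\frac{p-x}{r}\Bigr)F_x(p)^2\dd p.
\]

\begin{lem}\label{lem:mono}
If $B_r(x)\subset\subset\Omega$ and $0<t\leq r$, then
\begin{gather}
 r\partial_rL=m-2,\qquad (m-2)^2\leq q,\qquad m\leq C\sqrt d,\label{eq:Lr}\\
 r\partial_r\Theta=q,\qquad r\nabla_x\Theta=\int\phi\,(y\cdot\nabla U+2)\nabla U,\label{eq:mono}\\
 d\leq4\Theta+8L+C,\label{eq:dL}\\
 d(x,t)\leq2d(x,r)+4\log(r/t)+C,\qquad q(x,t)\leq(r/t)^nq(x,r).\label{eq:slow}
\end{gather}
If $B_{2r}(x)\subset\subset\Omega$, then
\begin{gather}
 D(x,r)+M(x,r)^2\leq Cd(x,2r),\qquad \Theta(x,r)\leq C(1+D(x,2r)),\label{eq:compare}\\
 q(x,r)\leq C\bigl(\Theta(x,2r)-\Theta(x,r)\bigr).\label{eq:drop}
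\end{gather}
\end{lem}
\begin{proof}
The functions $d,m,L$ are $C^1$ in $(x,r)$, and by scaling it suffices to compute at $(0,1)$. Testing \eqref{eq:L} with $\zeta$ gives $m=-\int\phi\,y\cdot\nabla u$. This and Cauchy--Schwarz prove \eqref{eq:Lr}.

For any $w\in H^1_{\rm loc}$ and $f\in L^1_{\rm loc}$, direct differentiation gives
\begin{multline}\label{eq:deriv}
 \frac{\mathrm d}{\mathrm dr}\Big|_{r=1}r^{2-n}\int\zeta(y/r)\bigl(\tfrac12|\nabla w|^2-f\bigr)\\
 =\int\phi\,(y\cdot\nabla w)^2-2\int\zeta f+\int\bigl(\cT(\nabla w)+fI\bigr):\nabla(\zeta y).
\end{multline}
For $w=u$ and $f=e^u$ the last integral vanishes. Hence
\begin{equation}\label{eq:half}
 r\partial_r(\tfrac12d-m)=\int\phi\,(y\cdot\nabla u)^2-2m\geq m^2-2m\geq-1.
\end{equation}
Subtracting $2r\partial_rL=2m-4$ gives $r\partial_r\Theta=q$. Next,
\[
 \nabla_x\Theta=\int\phi\,\bigl(\tfrac12|\nabla u|^2-e^u\bigr)y+2\int\phi\nabla u.
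\]
Testing \eqref{eq:S} with $\zeta$ times a constant vector shows that the first integral equals $\int\phi\,(y\cdot\nabla u)\nabla u$. This proves \eqref{eq:mono}.

Since $m\leq d/4+C$, we obtain \eqref{eq:dL}, and \eqref{eq:half} gives the first inequality in \eqref{eq:slow}. The second holds because $\phi$ is radially decreasing. Together with \eqref{eq:mono}, it gives \eqref{eq:drop}. Finally, \eqref{eq:compare} follows from $\zeta\geq c$ on $B_{1/2}$, from \eqref{eq:Lr}, and from $-L\leq\int\phi e^U\leq CM$.
\end{proof}

\begin{lem}\label{lem:bdd}
If $B_r(x)\subset\subset\Omega$ and $u\leq-2\log r$ almost everywhere in $B_r(x)$, then $u$ is smooth there. On $B_{r/2}(x)$ it satisfies $r^2e^u\leq CM(x,r)$ and $r^2|\nabla u|^2\leq C(1+D(x,r))$.
\end{lem}
\begin{proof}
Take $B_r(x)=B_1$. The Newtonian potential $w$ of $e^u\mathbf1_{B_1}$ satisfies $0\leq w\leq C$ and $|\nabla w|\leq C$, and $u-w$ is harmonic. Apply the mean value inequality to the subharmonic functions $e^{u-w}$ and $|\nabla(u-w)|^2$. Smoothness follows by elliptic bootstrap.
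\end{proof}

\subsection{A gap in codimension two}
No energy bound is assumed in the next two lemmas.

\begin{lem}\label{lem:gap}
If $B_r(x)\subset\subset\Omega$ and $Z$ is a linear subspace of dimension $n-2$, then
\[
 r^{-n}\int_{B_r(x)}\bigl(F_x^2+r^2|\nabla_Zu|^2\bigr)\geq c.
\]
\end{lem}
\begin{proof}
Take $B_r(x)=B_1$, and suppose that the integral equals $\va^2\leq1$. Use coordinates $(z,y)\in Z\times Z^\perp$ and put $\varrho=|y|$. The function $w=\varrho u_\varrho+2=F_0-z\cdot\nabla_zu$ satisfies $\|w\|_{L^2(B_1)}\leq2\va$.

Fix a smooth $a(z)\geq0$ supported in $\{|z|<\frac12\}$ with $\int a\dd z=1$. Fix a smooth non-increasing $\chi(\varrho)$ that equals $1$ near $0$ and vanishes for $\varrho\geq\frac12$. Let $X=a\chi\,(0,y)$. Then $\dv X=ab$, where $b=2\chi+\varrho\chi'$ equals $2$ near $\varrho=0$. Testing \eqref{eq:L} with $ab$ gives
\[
 \int e^u\dv X=\int b\,\nabla a\cdot\nabla_zu+\int ab'\,\frac{w-2}{\varrho}=8\pi+O(\va).
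\]
On the other hand,
\[
 \cT(\nabla u):\nabla X=-a\chi|\nabla_zu|^2+\chi\,(w-2)\nabla a\cdot\nabla_zu+a\varrho\chi'\bigl(u_\varrho^2-\tfrac12|\nabla u|^2\bigr).
\]
The first two terms have integral $O(\va)$. Since $\chi'\leq0$, the third is at least $a\chi'(w-2)^2/(2\varrho)$, whose integral is $-4\pi+O(\va)$. Thus \eqref{eq:S} gives $0\geq4\pi-C\va$.
\end{proof}

For a finite measure $\mu$, put
\[
 \beta_\mu(x,r)^2=r^{-k-2}\inf_V\int_{B_r(x)}\dist(y,V)^2\dd\mu(y),
\]
where $V$ ranges over affine planes of dimension $k=n-3$.

\begin{lem}\label{lem:beta}
If $B_{5r}(x)\subset\subset\Omega$, then for every finite measure $\mu$,
\begin{equation}\label{eq:beta}
 \beta_\mu(x,r)^2\leq Cr^{-k}\int_{B_r(x)}q(y,4r)\dd\mu(y).
\end{equation}
Moreover, for each $\rho\in(0,1)$ there is $\va=\va(n,\rho)>0$ such that the set $\{y\in B_r(x):q(y,4r)\leq\va\}$ lies within distance $\rho r$ of an affine $k$-plane.
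\end{lem}
\begin{proof}
We may assume that $B_r(x)=B_1$ and that $\mu$ is a probability measure on $B_1$. Let $b$ be its barycenter. Let $1\geq\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of its covariance matrix, with orthonormal eigenvectors $e_i$. Pointwise,
\[
 \int F_y^2\dd\mu(y)=F_b^2+\sum_i\lambda_i(\partial_{e_i}u)^2.
\]
Integrate over $B_1(b)$, which lies in $B_3(y)$ for every $y\in B_1$. Lemma~\ref{lem:gap} gives $c\lambda_{n-2}\leq\int q(y,4)\dd\mu$. Since $\beta_\mu(0,1)^2=\lambda_{n-2}+\lambda_{n-1}+\lambda_n$, this proves \eqref{eq:beta}.

If the last assertion fails, the set contains $k+2$ points that are $\rho$-independent. Their counting measure has $\beta_\mu(0,1)\geq c(n,\rho)$. For small $\va$ this contradicts \eqref{eq:beta}.
\end{proof}

\section{The Morrey estimate}\label{sec:morrey}

\subsection{A regularity criterion}

\begin{prop}\label{prop:eps}
There is $K_0=K_0(n)>0$ with the following property. If $B_2\subset\subset\Omega$, $K\geq K_0$, and $\Theta(x,1)\leq-K$ for all $x\in B_1$, then $u\leq-K/8$ almost everywhere in $B_{1/2}$.
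\end{prop}
\begin{proof}
Let $K_0$ be large. For $x\in B_1$ and $r\leq1$, monotonicity, \eqref{eq:dL} and \eqref{eq:Lr} give
\begin{equation}\label{eq:largeL}
 L\geq K/4,\qquad d\leq8L,\qquad |r\partial_r\sqrt L|\leq C.
\end{equation}

{\bf Claim.} Let $B_R(x)\subset B_1$, $R\leq\frac14$ and $A\geq K/4$. If $L(y,t)\geq A$ for all $y\in B_R(x)$ and $t\leq R$, then
\[
 L(x,R/2)\geq A+2\log2-C_*Ae^{-A},\qquad C_*=C_*(n).
\]

We may assume $L(x,R/2)\leq A+2$. Then \eqref{eq:largeL} gives $L(x,4R)\leq CA$, and hence $D(x,2R)\leq CA$. Let $G$ be the Hardy--Littlewood maximal function of $|\nabla u|\mathbf1_{B_{2R}(x)}$. For $y\in B_R(x)$ and $t\leq R$, the $t$-derivative of $\int\phi(z)u(y+tz)\dd z$ is bounded by $CG(y)$. So at almost every $y\in B_R(x)$,
\[
 u(y)\leq-A-2\log t+CtG(y)\qquad(0<t\leq R).
\]
As in Hedberg's inequality \cite{He}, choose $t=(R^{-1}+G(y))^{-1}$. This gives $e^{u(y)}\leq Ce^{-A}(R^{-1}+G(y))^2$. By the $L^2$ maximal theorem,
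\[
 M(x,R)\leq Ce^{-A}(1+D(x,2R))\leq CAe^{-A}.
\]
Thus $m(x,t)\leq CAe^{-A}$ for $R/2\leq t\leq R$. Integrating $t\partial_tL=m-2$ proves the claim.

Set $r_j=2^{-j-2}$, $A_0=K/4$ and $A_{j+1}=A_j+2\log2-C_*A_je^{-A_j}$. For large $K_0$ we have $A_j\geq A_0+j$. The error terms then sum to at most $1$, so $A_j\geq A_0+2j\log2-1$. By the claim and induction, $L(x,r)\geq A_j$ whenever $|x|<\frac12+2r_j$ and $r\leq r_j$. For $x\in B_{1/2}$ it follows that
\[
 \int\phi(y)u(x+r_jy)\dd y\leq-A_j-2\log r_j\leq-K/4+1+4\log2\leq-K/8.
\]
Now let $j\to\infty$.
\end{proof}

From now on $K_1=K_0+1$.

\begin{cor}\label{cor:point}
Suppose that $B_{2r}(x)\subset\subset\Omega$, $\Theta(x,r)\leq-K_1$ and $0<\tau\leq cr/(1+D(x,2r))$. Then $u\leq-2\log\tau$ in $B_\tau(x)$.
\end{cor}
\begin{proof}
By \eqref{eq:mono}, $r|\nabla_x\Theta(\cdot,r)|\leq C(1+D(x,2r))$ on $B_r(x)$. If $c$ is small, then $\Theta(y,2\tau)\leq\Theta(y,r)\leq-K_0$ for $y\in B_{2\tau}(x)$. Apply Proposition~\ref{prop:eps} to $u_{x,2\tau}$.
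\end{proof}

\subsection{Higher integrability}

\begin{prop}\label{prop:int}
If $B_2\subset\subset\Omega$, $\Lambda\geq1$, and $\Theta(x,1)\leq\Lambda$ for all $x\in B_1$, then
\[
 \int_{B_{1/2}}e^{5u/4}\leq e^{C\Lambda}\bigl(1+D(0,2)\bigr)^3.
\]
\end{prop}
\begin{proof}
Let $\rho=\rho(n)\leq\frac1{16}$ be chosen below, and take $\va$ from Lemma~\ref{lem:beta}. Put $S_0=B_{1/2}$, and for $J\geq1$ put
\[
 S_J=\{x\in B_{1/2}:\Theta(x,\rho^J)>-K_1\}.
\]
For $x\in S_J$, let $I(x)$ be the set of $j\in\{1,\dots,J\}$ with $q(x,4\rho^j)>\va$. By \eqref{eq:drop}, it has at most $Q=C(\Lambda+K_1)/\va$ elements.

Fix such a set $I$, and cover $E_I=\{x\in S_J:I(x)=I\}$ successively by balls of radii $\rho,\dots,\rho^{J+1}$ centered in $E_I$. The first cover needs $C\rho^{-n}$ balls. Each ball of radius $\rho^j$ is replaced by at most $C\rho^{-n}$ balls if $j\in I$. If $j\notin I$, then $C\rho^{-k}$ balls suffice, by Lemma~\ref{lem:beta}. Here $C$ does not depend on $\rho$. There are at most $2^J$ sets $I$, so
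\[
 |S_J|\leq C\rho^{-3Q}(2C\rho^3)^J.
\]
Choose $\rho$ with $2C\leq\rho^{-1/4}$. Then $|S_J|\leq e^{C\Lambda}\rho^{11J/4}$.

Let $N=1+D(0,2)$. By \eqref{eq:slow} and \eqref{eq:compare}, $D(x,2\rho^J)\leq C(N+J)$ for $x\in B_{1/2}$. Corollary~\ref{cor:point} gives $e^u\leq C\rho^{-2J}(N+J)^2$ on $S_{J-1}\setminus S_J$. Therefore
\[
 \int_{B_{1/2}}e^{5u/4}\leq e^{C\Lambda}\sum_{J\geq1}\rho^{J/4}(N+J)^{5/2}\leq e^{C\Lambda}N^3.\qedhere
\]
\end{proof}

We shall use this bound through the elementary inequality
\begin{equation}\label{eq:elem}
 t_+e^t\leq Te^t+8e^{-T/8}e^{5t/4}\qquad(t\in\R,\ T\geq0).
\end{equation}

\subsection{Control of the averages}

\begin{proof}[Proof of Theorem~\ref{thm:morrey}]
Let $\Lambda=1+\int_{B_2}|\nabla u|^2$ and $r_0=\frac1{64}$. By \eqref{eq:compare} and monotonicity,
\begin{equation}\label{eq:top}
 \Theta(y,t)\leq C\Lambda\qquad(y\in B_{3/2},\ t\leq\tfrac18).
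\end{equation}
Fix $x\in B_1$. By \eqref{eq:compare}, it suffices to prove $d(x,r)\leq C\Lambda$ for $r\leq r_0$.

\emph{Step 1. If $r\leq r_0$, $\Theta(x,r)\geq-K_1$ and $q(x,r)\leq1$, then $L(x,r)\leq C\Lambda$.}

Write $L,d,m$ for the values at $(x,r)$, and assume $L\geq\Lambda$. By \eqref{eq:Lr}, \eqref{eq:dL} and \eqref{eq:top}, the function $\sqrt{\Lambda+L(x,t)_+}$ is $C$-Lipschitz in $\log t$ for $t\leq\frac18$. Hence $L(x,8r)\leq CL$ and $D(x,4r)\leq CL$. Proposition~\ref{prop:int}, applied to $u_{x,2r}$, shows that $U=u_{x,r}$ satisfies $\int_{B_1}e^{5U/4}\leq e^{C\Lambda}L^3$. Also $m\leq3$ by \eqref{eq:Lr}. So \eqref{eq:elem} with $T=C(\Lambda+\log L)$ gives
\[
 \int\zeta Ue^U\leq C(\Lambda+\log L).
\]
Test the equation for $U$ with $\zeta(U+L)$, and use $\int\phi(U+L)=0$. We get
\[
 d=\int\zeta Ue^U+mL+\int\phi\,(U+L)(y\cdot\nabla U+2).
\]
By Poincar\'e's inequality, the last term is at most $C\sqrt{D(x,r)q(x,r)}\leq C\sqrt L$. Thus $d\leq3L+C(\Lambda+\sqrt L)$. But $d=2\Theta+2m+4L\geq4L-2K_1$. Hence $L\leq C\Lambda$.

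\emph{Step 2. If $r\leq r_0$ and $\Theta(x,r)\geq-K_1$, then $d(x,r)\leq C\Lambda$.}

Let $r'$ be the least $t\in[r,r_0]$ with $q(x,t)\leq1$, or $r'=r_0$ if there is none. Then $L(x,r')\leq C\Lambda$, by Step~1 in the first case and by $2L\leq\frac12d+K_1$ in the second. On $(r,r')$ we have $|t\partial_tL|\leq\sqrt q\leq q=t\partial_t\Theta$. Hence
\[
 L(x,r)\leq L(x,r')+\Theta(x,r')-\Theta(x,r)\leq C\Lambda,
\]
and \eqref{eq:dL} applies.

\emph{Step 3. The remaining radii.}

Let $r_x$ be the infimum of the radii covered by Step~2, or $r_x=r_0$ if there are none. Then $d(x,r)\leq C\Lambda$ for $r_x<r<1$, and we are done if $r_x=0$. Otherwise $\Theta(x,r_x)\leq-K_1$ and $D(x,2r_x)\leq C\Lambda$. Corollary~\ref{cor:point} gives $u\leq-2\log\tau$ in $B_\tau(x)$, with $\tau=cr_x/\Lambda$. For $\tau/2\leq r\leq r_x$, the bound $d(x,r)\leq C\Lambda$ follows from \eqref{eq:slow}. Lemma~\ref{lem:bdd} then gives $|\nabla u|^2\leq C\Lambda\tau^{-2}$ in $B_{\tau/2}(x)$, which covers $r<\tau/2$.
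\end{proof}

Step~3 also shows the following. If $x\in B_1$, $r\leq r_0$ and $\Theta(x,r)<-K_1$, then $u$ is smooth near $x$ and
\begin{equation}\label{eq:pointwise}
 |\nabla u(x)|+e^{u(x)/2}\leq C\Lambda^{3/2}r^{-1}.
\end{equation}

\section{Proof of Theorem \ref{thm:mass}}\label{sec:mass}

\subsection{Solutions with a large harmonic part}
Suppose $u=h+v$ with $h$ harmonic. Then $\cT(\nabla h)$ is divergence free, and the mixed part of $\cT(\nabla h+\nabla v)$ has divergence $\Delta v\,\nabla h=-e^u\nabla h$. So \eqref{eq:S} becomes
\begin{equation}\label{eq:Sv}
 \dv\bigl(\cT(\nabla v)+e^uI\bigr)=e^u\nabla h.
\end{equation}
The Dirichlet energy of a negative harmonic function $h$ can be of order $h(0)^2$. The point of the next lemma is that only the first power of $h(0)$ appears.

\begin{lem}\label{lem:back}
There are $\ell_0,c_0>0$, depending only on $n$, with the following property. Let $B_3\subset\subset\Omega$ and $u=h+v$ in $B_3$, where $h<0$ is harmonic and $v\geq0$. Put $\ell=-h(0)$ and $N=\int_{B_3}(v^2+|\nabla v|^2)$, and assume $\ell\geq\ell_0$. Then:
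\begin{enumerate}
\item $\int_{B_{1/2}}e^{5u/4}\leq e^{C(N+\ell)}$;
\item if $N\leq c_0\ell$, then $u\leq0$ in $B_{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $N<\infty$. By Harnack's inequality, $c\ell\leq|h|\leq C\ell$ and $|\nabla h|\leq C|h|$ in $B_2$. Since $|h|=v-u$ and $-ue^u\leq1$,
\begin{equation}\label{eq:force}
 e^u|\nabla h|\leq C(ve^u+1)\quad\text{in }B_2.
\end{equation}
Fix $x\in B_1$ and let $r=1/\ell$. Put
\[
 V_t(y)=v(x+ty),\qquad a(t)=\int\zeta|\nabla V_t|^2,\qquad P=1+N+\max_{r\leq t\leq1}a(t).
\]
We have $\|t\partial_tV_t\|_{L^2(B_1)}^2\leq Ca(2t)$. Integrating from $t=\frac12$ gives
\begin{equation}\label{eq:Vt}
 \|V_t\|_{L^2(B_1)}\leq C\sqrt P\,|\log t|\qquad(r\leq t\leq\tfrac12).
\end{equation}
Test $-\Delta V_t=e^{u_{x,t}}$ with $\zeta$ and with $\zeta V_t$. For $r\leq t\leq\frac12$ this gives
\[
 m(x,t)=-\int\phi\,y\cdot\nabla V_t\leq C\sqrt{a(t)},\qquad
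 \int\zeta V_te^{u_{x,t}}=a(t)-\int\phi V_t\,y\cdot\nabla V_t\leq CP\log^2t.
\]
Now apply \eqref{eq:deriv} with $w=V_t$ and $f=e^{u_{x,t}}$. Estimating its last term by \eqref{eq:Sv} and \eqref{eq:force}, we obtain
\[
 t\partial_t\bigl(\tfrac12a(t)-m(x,t)\bigr)\geq-1-CPt\log^2t.
\]
Hence, for $r\leq t\leq t_1\leq\frac12$,
\[
 a(t)\leq C+2a(t_1)+4\log\ell+CP\int_0^{t_1}\log^2\tau\dd\tau.
\]
Fix $t_1=t_1(n)$ so that the last term is at most $P/2$. Since $a(t)\leq CN$ for $t\geq t_1$, we conclude that $P\leq C(N+\log\ell)$.

At scale $r$ the harmonic part has bounded energy, so $d(x,r)+D(x,2r)\leq CP$. By the mean value property and \eqref{eq:Vt}, $-L(x,r)\leq h(x)+C\sqrt P\log\ell$. For large $\ell_0$ it follows that
\[
 \Theta(x,r)\leq CN-c\ell\qquad(x\in B_1).
\]
Cover $B_{1/2}$ by $C\ell^n$ balls $B_{r/2}(x)$ with $x\in B_{1/2}$. Applying Proposition~\ref{prop:int} to each $u_{x,r}$ and summing proves (1). If $N\leq c_0\ell$ with $c_0$ small, Proposition~\ref{prop:eps} applied to $u_{x,r}$ gives $u\leq2\log\ell-c\ell/16\leq0$. This proves (2).
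\end{proof}

\subsection{A positive form of the stress}
Let $\Gamma(x)=|x|^{-s}/(s|\mathbb S^{n-1}|)$ be the fundamental solution of $-\Delta$. In double integrals we write $\xi=(x-y)/|x-y|$. The following symmetrization is classical; compare its use for the Keller--Segel system in \cite{SS}.

\begin{lem}\label{lem:two}
Let $f\geq0$ be integrable with compact support, let $v=\Gamma*f$, and assume $\int fv<\infty$. For every Lipschitz vector field $X$ on $\R^n$,
\begin{equation}\label{eq:two}
 -2\int\cT(\nabla v):\nabla X=s\iint\Gamma(x-y)\frac{(X(x)-X(y))\cdot\xi}{|x-y|}f(x)f(y)\dd x\dd y.
\end{equation}
For every unit vector $e$,
\begin{equation}\label{eq:pd}
 \iint\Gamma(x-y)\bigl(1-s(e\cdot\xi)^2\bigr)f(x)f(y)\dd x\dd y\geq0.
\end{equation}
\end{lem}
\begin{proof}
If $f$ is bounded, then $\dv\cT(\nabla v)=-f\nabla v$ and $\nabla v=O(|x|^{1-n})$ at infinity. So the left side of \eqref{eq:two} equals $-2\int fX\cdot\nabla v$. Insert $\nabla\Gamma(x)=-s\Gamma(x)x/|x|^2$ and symmetrize in $x$ and $y$. For general $f$, apply this to $\min(f,j)$. The gradients of the potentials converge in $L^2$, and the right side converges by dominated convergence. Taking $X(x)=(x\cdot e)e$ shows that the integral in \eqref{eq:pd} equals $2\int(\partial_ev)^2$.
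\end{proof}

\subsection{Barriers for sets of finite measure}
For a symmetric matrix $Q$, let $\sigma(Q)$ be the sum of its $s$ smallest eigenvalues.

\begin{lem}\label{lem:barrier}
Let $\Sigma$ be a non-empty relatively closed subset of $B_{3/4}$. Suppose that a finite Radon measure $\nu$ satisfies $\nu(B_r(x))\geq\frac12r^s$ for all $x\in\Sigma$ and $r<\frac14$. Then there are a ball $B\subset\subset B_{3/4}$ centered on $\Sigma$ and a function $g\in C^\infty(\R^n)$ such that
\begin{enumerate}
\item $g>0$ at the center of $B$, and $g<0$ on $\Sigma\cap\partial B$;
\item $\sigma(\nabla^2g)>0$ on $\Sigma\cap B\cap\{g=0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the convex function
\[
 G(p)=\sup_{x\in\Sigma}\bigl(p\cdot x-\tfrac12|x|^2\bigr)=\tfrac12|p|^2-\tfrac12\dist(p,\Sigma)^2.
\]
For $p$ in a small ball $B'$ centered on $\Sigma$, the supremum is attained. By Alexandrov's theorem \cite[Chapter~6]{EG}, $G$ has a second-order expansion at almost every $p\in B'$, with Hessian $H_p\geq0$. At such a point the maximizer is $x_p=\nabla G(p)\in\Sigma$.

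\emph{Case 1. Some $H_p$ has rank at most $s-1$.}
Let $\va>0$ and $H=H_p+\va I$. For $x\in\Sigma$ and all small $w$,
\[
 (p+w)\cdot x-\tfrac12|x|^2\leq G(p+w)\leq G(p)+w\cdot x_p+\tfrac12w^THw.
\]
Taking $w=H^{-1}(x-x_p)$ shows that
\[
 g_0(x)=p\cdot x-\tfrac12|x|^2-G(p)+\tfrac12(x-x_p)^TH^{-1}(x-x_p)
\]
is non-positive on $\Sigma$ near $x_p$. Also $g_0(x_p)=0$. For small $\tau$, let $B=B_\tau(x_p)$ and $g=g_0-|x-x_p|^2+\tau^2/2$. Then (1) holds. The matrix $\nabla^2g=H^{-1}-3I$ has all eigenvalues above $-3$, and its largest eigenvalue $\va^{-1}-3$ has multiplicity at least three. So (2) holds if $\va$ was chosen small.

\emph{Case 2. Every $H_p$ has rank at least $s$.}
The map $\nabla G$ is approximately differentiable almost everywhere, with differential $H_p$. By \cite[3.1.16]{Fe}, there are a $C^1$ map $\Phi$ and a set $E\subset B'$ of positive measure on which $\Phi(p)=x_p$ and $\nabla\Phi(p)=H_p$. Take a density point $p_0\in E$ and an $s$-plane on which $H_{p_0}$ is injective. Near $p_0$, the map $\Phi$ embeds every small disc parallel to this plane. By Fubini's theorem, one such disc meets $E$ in positive $\cH^s$ measure. Its image is a $C^1$ submanifold $\mathcal N$ of dimension $s$ with $\cH^s(\mathcal N\cap\Sigma)>0$.

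By the density theorem \cite[Theorem~2.56]{AFP}, $\nu(B_r(x)\setminus\mathcal N)=o(r^s)$ at $\cH^s$-almost every $x\in\mathcal N$. Fix such a point $x\in\mathcal N\cap\Sigma$. If $x'\in\Sigma$ and $t=\dist(x',\mathcal N)$, then $B_t(x')\subset B_{2|x'-x|}(x)\setminus\mathcal N$. The lower bound for $\nu$ therefore gives $t=o(|x'-x|)$ as $x'\to x$.

Consequently, given $\va>0$, a translation, a rotation and a dilation move $x$ to $0$ and give
\[
 \Sigma\cap\overline B_2\subset\{(z,y)\in\R^s\times\R^2:|y|\leq\va\}.
\]
In these coordinates let $B=B_2$, $g_0=1-|z|^2+n|y|^2$ and $g=e^{ng_0}-1$. For small $\va$, (1) holds. Where $|z|=1$ and $y=0$, the eigenvalues of $n^{-1}\nabla^2g$ are $-2$ with multiplicity $s-1$, $2n$ with multiplicity two, and $4n-2$. So $\sigma(\nabla^2g)>0$ on that sphere. For small $\va$, the set $\Sigma\cap B\cap\{g=0\}$ is close to the sphere, and (2) follows.
\end{proof}

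\subsection{Exclusion of concentration}
Call a ball $B_r(x)\subset\subset\Omega$ \emph{good} if $u\leq-2\log r$ almost everywhere in $B_{r/2}(x)$, and \emph{bad} otherwise.

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
It suffices to find $\delta(n)>0$ such that $M\geq\delta(n)$ on every bad ball of every solution. For small $\delta_n$, the balls $B_{1/2}(x)$ with $x\in B_1$ are then good, and Lemma~\ref{lem:bdd} gives the theorem. Suppose that there is no such $\delta(n)$.

\emph{Step 1. Choice of the sequence.}
Fix one solution and one bad ball. We claim that the infimum of $M$ over the bad balls inside it is positive. Indeed, by Theorem~\ref{thm:morrey}, $d$ is bounded on all balls inside it by a constant $C_u$. For such a ball $B_r(x)$, Jensen's inequality gives
\[
 \Theta(y,r/8)\leq C_u+2\log\bigl(CM(x,r)\bigr)\qquad(y\in B_{3r/4}(x)).
\]
If $M(x,r)$ is small in terms of $C_u$, Proposition~\ref{prop:eps} shows that $B_r(x)$ is good. This proves the claim.

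Choose a bad ball on which $M$ is at most twice this infimum, and rescale it to $B_1$. In this way we obtain stationary weak solutions $u_j$, each defined near $\overline B_1$, for which $B_1$ is bad, $\kappa_j:=\int_{B_1}e^{u_j}\to0$, and
\begin{equation}\label{eq:minimal}
 \int_{B_r(x)}e^{u_j}\geq\tfrac12\kappa_jr^s\quad\text{for every bad ball }B_r(x)\subset B_1.
\end{equation}

Put $f_j=e^{u_j}\mathbf1_{B_1}$. After passing to a subsequence, $\kappa_j^{-1}f_j\dd x$ converges weakly to a measure $\nu$, and the essential supports of $(u_j)_+\mathbf1_{B_1}$ converge in the Hausdorff distance. Let $\Sigma$ be the intersection of the limit set with $B_{3/4}$. It is non-empty because $B_1$ is bad. Moreover,
\begin{equation}\label{eq:bad}
 \text{if $x\in\Sigma$ and $r<\tfrac14$, then $B_r(x)$ is bad for all large $j$.}
\end{equation}
Otherwise Lemma~\ref{lem:bdd} and $\kappa_j\to0$ would give $u_j<0$ in $B_{r/4}(x)$ for infinitely many $j$. By \eqref{eq:minimal} and \eqref{eq:bad}, the pair $\Sigma,\nu$ satisfies the hypotheses of Lemma~\ref{lem:barrier}.

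\emph{Step 2. The energy measures.}
In the rest of the proof, constants may depend on fixed sets and test functions, but not on $j$.

Let $v_j=\Gamma*f_j$ and $h_j=u_j-v_j$. Testing \eqref{eq:L} with a cutoff times $|\varphi|$ shows that $\varphi\mapsto\int f_j\varphi$ is bounded for the norm $\|\nabla\varphi\|_{L^2(\R^n)}$. Hence $\int f_jv_j<\infty$. The function $h_j$ is harmonic in $B_1$, and $e^{h_j}\leq e^{u_j}$ is subharmonic. So $e^{h_j}\leq C\kappa_j$ in $B_{7/8}$, and $\ell_j:=-h_j(0)\to\infty$. By Harnack's inequality,
\begin{equation}\label{eq:hj}
 c\ell_j\leq-h_j\leq C\ell_j,\qquad|\nabla h_j|\leq C\ell_j,\qquad v_j\leq(u_j)_++C\ell_j\qquad\text{in }B_{3/4}.
\end{equation}
The last inequality implies $v_j^2\leq C\ell_jv_j+Ce^{u_j}$. Since $\int_{B_1}v_j\leq C\kappa_j$, we get $\int_{B_{3/4}}v_j^2\leq C\kappa_j\ell_j$.

Define the finite measures $\mu_j=\ell_j^{-1}v_jf_j\dd x$. We have no uniform bound for their masses. We claim that, for $O\subset B_{3/4}$ open and $K\subset O$ compact,
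\begin{align}
 \mu_j(K)&\to0\quad\text{if }K\cap\Sigma=\emptyset,\label{eq:P1}\\
 \mu_j(O)&\not\to0\quad\text{if }O\cap\Sigma\neq\emptyset,\label{eq:P2}\\
 \mu_j(K)&\leq o(1)\bigl(1+\mu_j(O)\bigr).\label{eq:P3}
\end{align}
In \eqref{eq:P1} we have $u_j\leq0$ on $K$ for large $j$, so \eqref{eq:hj} gives $\mu_j(K)\leq C\kappa_j$.

For the other two, let $B_{4r}(x)\subset O$. Caccioppoli's inequality for $-\Delta v_j=f_j$ gives
\[
 \int_{B_{3r}(x)}(v_j^2+|\nabla v_j|^2)\leq C\ell_j\bigl(\mu_j(O)+\kappa_j\bigr).
\]
Apply Lemma~\ref{lem:back} to $(u_j)_{x,r}$, with harmonic part $h_j(x+r\,\cdot)+2\log r$. If $\mu_j(O)\to0$, part (2) shows that $B_r(x)$ is good for large $j$. For $x\in\Sigma$ this contradicts \eqref{eq:bad}, which proves \eqref{eq:P2}. Part (1) and a finite covering of $K$ give $\int_Ke^{5u_j/4}\leq e^{T_j/8}$, where $T_j=C\ell_j(1+\mu_j(O))$. By \eqref{eq:hj} and \eqref{eq:elem},
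\[
 \ell_j\mu_j(K)\leq C\ell_j\kappa_j+T_j\kappa_j+8.
\]
This proves \eqref{eq:P3}.

\emph{Step 3. Approximate stationarity.}
Let $x\in B_{3/4}$ and $r\leq\frac18$. The mean value property and Jensen's inequality give
\[
 r^{-s}\int_{B_r(x)}f_j\leq\frac{C}{|B_r|}\int_{B_r(x)}v_j
 \leq C\Bigl(\log\frac{\kappa_j}{|B_r|}-h_j(x)\Bigr)\leq C(\ell_j+|\log r|).
\]
Summing over dyadic annuli, $\int|x-y|\Gamma(x-y)f_j(y)\dd y\leq C\ell_j$. Therefore
\begin{equation}\label{eq:err}
 \frac1{\ell_j}\int_{B_{3/4}}\int_{B_1}|x-y|\,\Gamma(x-y)f_j(y)f_j(x)\dd y\dd x\leq C\kappa_j\to0.
\end{equation}
Define, for almost every $x$,
\[
 A_j(x)=\frac{s}{v_j(x)}\int\Gamma(x-y)\,\xi\otimes\xi\,f_j(y)\dd y.
\]
Then $A_j\geq0$ and $\tr A_j=s$.

Let $X$ be a $C^{1,1}$ vector field with compact support in $B_{3/4}$. By \eqref{eq:Sv} and \eqref{eq:hj}, the left side of \eqref{eq:two} for $v=v_j$ is $O(\kappa_j\ell_j)$. The quotient on the right side differs from $\nabla X(x):\xi\otimes\xi$ by $O(|x-y|)$, and both vanish unless $x$ or $y$ lies in $B_{3/4}$. So \eqref{eq:err} gives
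\begin{equation}\label{eq:stat}
 \int A_j:\nabla X\dd\mu_j\to0.
\end{equation}

Let $\psi\geq0$ be Lipschitz with compact support in $B_{3/4}$. Apply \eqref{eq:pd} to $\psi f_j$, and use \eqref{eq:err} to replace $\psi(x)\psi(y)$ by $\psi(x)^2$. For each unit vector $e$ this gives
\[
 \int\psi^2e^TA_je\dd\mu_j\leq\int\psi^2\dd\mu_j+o(1).
\]
If $Q$ is a constant symmetric matrix with eigenvalues $\lambda_1\leq\dots\leq\lambda_n$ and orthonormal eigenvectors $e_i$, then $A_j:Q\geq s\lambda_s-\sum_{i<s}(\lambda_s-\lambda_i)e_i^TA_je_i$. Hence
\begin{equation}\label{eq:convex}
 \int\psi^2A_j:Q\dd\mu_j\geq\sigma(Q)\int\psi^2\dd\mu_j-o(1).
\end{equation}
The errors in \eqref{eq:stat} and \eqref{eq:convex} do not involve the mass of $\mu_j$.

\emph{Step 4. A doubling estimate.}
Take $B$ and $g$ from Lemma~\ref{lem:barrier}. The set $K=\Sigma\cap\overline B\cap\{g\geq0\}$ is a compact subset of $B$. Choose $a>0$, smaller than the value of $g$ at the center of $B$, such that $\sigma(\nabla^2g)>0$ on $K\cap\{g\leq a\}$. The open set $O=B\cap\{g>a\}$ meets $\Sigma$.

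Cover $K$ by $O$ and finitely many small balls centered in $K\cap\{g\leq a\}$. This yields $\gamma>0$ and non-negative functions $\chi_0,\dots,\chi_l\in C_c^\infty(B)$ such that
\begin{itemize}
\item $\chi:=\sum_i\chi_i^2$ equals $1$ on an open neighborhood $W$ of $K$;
\item $\supp\chi_0\subset O$;
\item for $i\geq1$, $\nabla^2g\geq Q_i$ on $\supp\chi_i$, where $Q_i$ is constant and $\sigma(Q_i)\geq\gamma$.
\end{itemize}
The compact set $K'=(\overline B\cap\{g\geq0\})\setminus W$ does not meet $\Sigma$, so $\mu_j(K')\to0$ by \eqref{eq:P1}.

Use $X=\chi g_+^2\nabla g$ in \eqref{eq:stat}. We have
\[
 \nabla X=2\chi g_+\nabla g\otimes\nabla g+\chi g_+^2\nabla^2g+g_+^2\nabla g\otimes\nabla\chi.
\]
The first term contributes a non-negative amount, because $A_j\geq0$. The third is supported in $K'$. In the second, apply \eqref{eq:convex} with $\psi=\chi_ig_+$ and $Q=Q_i$ for $i\geq1$. The result is
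\[
 \gamma\int\chi g_+^2\dd\mu_j\leq C\mu_j(\supp\chi_0)+o(1).
\]
Since $\chi g_+^2\geq a^2$ on $O\setminus K'$, it follows that
\[
 \mu_j(O)\leq C\mu_j(\supp\chi_0)+o(1).
\]
By \eqref{eq:P3}, the right side is at most $o(1)(1+\mu_j(O))$. Hence $\mu_j(O)\to0$, which contradicts \eqref{eq:P2}.
\end{proof}

\section{Structure of the singular set}\label{sec:sing}

We use two published results. In both, $k\geq1$.

\smallskip
\noindent\emph{Discrete Reifenberg theorem} \cite[Theorem~3.4]{NV}. There are $\delta_0,C_0>0$, depending only on $n$, with the following property. Let $B_{r_i}(x_i)\subset B_2$ be disjoint balls with $x_i\in B_1$, and let $\mu=\sum r_i^k\delta_{x_i}$. If
\begin{equation}\label{eq:carleson}
 \int_{B_\tau(x)}\int_0^\tau\beta_\mu(y,t)^2\frac{\mathrm dt}{t}\dd\mu(y)\leq\delta_0\tau^k
\end{equation}
for all $B_\tau(x)\subset B_2$, then $\sum r_i^k\leq C_0$.

\smallskip
\noindent\emph{Rectifiability criterion} \cite{AT}. Let $E$ be a Borel set with $\cH^k(E)<\infty$, and let $\mu=\cH^k\llcorner E$. If $\int_0^1\beta_\mu(y,t)^2\,\mathrm dt/t<\infty$ for $\mu$-almost every $y$, then $E$ is countably $k$-rectifiable.

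\subsection{Packing under a small drop of \texorpdfstring{$\Theta$}{Theta}}

\begin{lem}\label{lem:pack}
There are $\eta>0$ and $C_0\geq1$, depending only on $n$, with the following property. Let $B_{12R}(x_*)\subset\subset\Omega$. Let $B_{r_i}(x_i)$ be finitely many disjoint balls with $x_i\in B_R(x_*)$, $r_i\leq R$ and $\Theta(x_i,8R)-\Theta(x_i,4r_i)\leq\eta$. Then $\sum r_i^k\leq C_0R^k$.
\end{lem}
\begin{proof}
First let $k=0$. If two centers were at distance $a\leq R$, then \eqref{eq:beta} for their counting measure, integrated over radii in $(a,2a)$, would give $\eta\geq c$. So for small $\eta$ the centers are $R$-separated, and the lemma follows.

Let $k\geq1$, and put
\[
 \theta=\sup_{x\in\R^n,\ t>0}\ t^{-k}\sum_{x_i\in B_t(x),\ r_i\leq t}r_i^k.
\]
The supremum is unchanged if we require $t\leq R$. We prove $\theta\leq C_0$ by induction on the number of balls. Removing one ball lowers $\theta$ by at most $1$, so we may assume $\theta\leq C_0+1$.

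Let $\mu=\sum r_i^k\delta_{x_i}$. By disjointness, $\beta_\mu(x_i,t)=0$ for $t\leq r_i$. For $t>r_i$, every center $x_l\in B_t(x_i)$ has $r_l<t$. For $\tau\leq2R$, \eqref{eq:beta} and Fubini's theorem therefore bound the left side of \eqref{eq:carleson} by
\[
 C\theta\sum_{x_l\in B_{2\tau}(x),\ r_l<\tau}r_l^k\int_{r_l}^\tau q(x_l,4t)\frac{\mathrm dt}{t}\leq C\theta^2\eta\,\tau^k.
\]
Choose $\eta$ with $C(C_0+1)^2\eta\leq\delta_0$. The same bound holds for every subfamily. Given $x$ and $t\leq R$, apply the rescaled Reifenberg theorem to the balls with $x_i\in B_t(x)$ and $r_i\leq t$. This gives $\theta\leq C_0$.
\end{proof}

For the rest of this section, $u$ is as in Theorem~\ref{thm:sing}, and $C$ may depend on $n$ and $\Lambda$. By \eqref{eq:top} and a rescaling of Theorem~\ref{thm:morrey},
\begin{equation}\label{eq:unif}
 \Theta(y,t)\leq C,\qquad D(y,t)\leq C\qquad(y\in B_{3/2},\ t\leq\tfrac18).
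\end{equation}

\begin{lem}\label{lem:spread}
For each $\rho\in(0,1)$ there is $\va=\va(n,\Lambda,\rho)\in(0,\min\{1,\eta\}/2)$ with the following property. Let $x\in B_1$ and $R\leq2^{-9}$. Let $x_0,\dots,x_k\in B_{2R}(x)$ be $\rho R$-independent, with $\Theta(x_i,32R)-\Theta(x_i,16R)\leq\va$. If $y\in B_{2R}(x)$ and $\Theta(y,\va R)\geq-K_1$, then
\[
 \Theta(y,\rho R/2)\geq\Theta(x_0,16R)-\eta/2.
\]
\end{lem}
\begin{proof}
Rescale so that $x=0$ and $R=1$. In this proof $C$ may also depend on $\rho$. Let $V$ be the affine span of the $x_i$, and let $y'\in B_6$ be the projection of $y$ onto $V$. By \eqref{eq:drop}, $q(x_i,16)\leq C\va$. Since $F_x$ is affine in $x$ and the $x_i$ are $\rho$-independent,
\begin{equation}\label{eq:inv}
 \int_{B_8}\bigl(F_{y'}^2+|\nabla_Vu|^2\bigr)\leq C\va.
\end{equation}

Let $a=|y-y'|\leq4$ and $\tau=\va^{1/(2n)}$. We claim that $a\leq C\tau$. Suppose $a>\tau$, and let $Z$ be spanned by $y-y'$ and the directions of $V$. We have $(y-y')\cdot\nabla u=F_{y'}-F_y$. So for $\tau\leq t\leq a$, Lemma~\ref{lem:gap} on $B_t(y)$ and \eqref{eq:inv} give
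\[
 c\leq q(y,2t)+C\va^{1/2}.
\]
For small $\va$, integration gives $c\log(a/\tau)\leq\Theta(y,8)-\Theta(y,\va)\leq C$. This proves the claim.

Now let $t=\rho/2$. The formula for $\nabla_x\Theta$ in \eqref{eq:mono}, with \eqref{eq:unif} and \eqref{eq:inv}, gives
\[
 |\Theta(y,t)-\Theta(y',t)|\leq C\tau,\qquad|\Theta(y',t)-\Theta(x_0,t)|\leq C\va^{1/2}.
\]
By \eqref{eq:slow}, $\Theta(x_0,16)-\Theta(x_0,t)\leq Cq(x_0,16)\leq C\va$. Add the three estimates and take $\va$ small.
\end{proof}

\subsection{The covering argument}
Put $\mathcal S_r=\{x\in B_1:\Theta(x,r)\geq-K_1\}$. These sets increase with $r$.

\begin{prop}\label{prop:cover}
There is $\rho=\rho(n)\leq2^{-9}$ such that, for $0<r\leq\rho$, the set $\mathcal S_r$ can be covered by $Cr^{-k}$ balls of radius $r$.
\end{prop}
\begin{proof}
We fix $\rho$ below and then take $\va$ from Lemma~\ref{lem:spread}. It suffices to show that every $\rho^J$-separated set $X_J\subset\mathcal S_{\rho^J}$ has at most $C\rho^{-Jk}$ points.

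\emph{Step 1. A tree.}
For $j=J-1,\dots,1$, let $X_j$ be a maximal $\rho^j$-separated subset of $X_{j+1}$. A vertex is a pair $v=(x_v,r_v)$ with $x_v\in X_j$ and $r_v=\rho^j$. The parent of a vertex of level $j+1$ is a vertex of level $j$ with nearest center. We identify the leaves with the points of $X_J$, and we regard each vertex as lying below itself. The point $x_v$ is a leaf below $v$, and all centers below $v$ lie in $B_{2r_v}(x_v)$.

Suppose that $r_w\leq r_v$ and $w$ is not below $v$. Then $|x_w-x_v|\geq r_v/4$. This is clear if $r_w=r_v$. Otherwise, the ancestor of $w$ with radius $\rho r_v$ has a parent other than $v$. Its center is then at distance at least $r_v/2$ from $x_v$, and within $2\rho r_v$ of $x_w$. Consequently the balls $B_{r_w/8}(x_w)$ are disjoint for any family of pairwise incomparable vertices.

Let $E(v)$ be the maximum of $\Theta(y,32r_v)$ over the leaves $y$ below $v$. Then $-K_1\leq E(v)\leq C$, and $E$ does not increase from parent to child. Call $v$ \emph{terminal} if $\va r_v<\rho^J$. Every leaf is terminal, and a terminal vertex has at most $C\va^{-n}$ leaves below it.

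\emph{Step 2. One drop of $E$.}
Fix a non-terminal vertex $v_0$ and put $E_0=E(v_0)$. Call a vertex $v$ below $v_0$ \emph{active} if it is not terminal and $E(v)>E_0-\va$. Let $\mathcal G$ be the family of inactive children of active vertices. Its members are pairwise incomparable, and each leaf below $v_0$ lies below one of them. We claim that
\begin{equation}\label{eq:G}
 \sum_{w\in\mathcal G}r_w^k\leq Cr_{v_0}^k.
\end{equation}

For an active $v$, let $Y_v$ be the set of leaves $y$ below $v$ with $\Theta(y,16r_v)>E_0-\va$. Call $v$ \emph{thin} if $Y_v$ lies within distance $\rho r_v$ of an affine $(k-1)$-plane. For $k=0$ this means that $Y_v$ is empty. Call the other active vertices \emph{thick}.

Every active child of $v$ has a leaf in $Y_v$. So a thin vertex has at most $C_1\rho^{1-k}$ active children, with $C_1=C_1(n)$.

If $v$ is thick, then $Y_v$ contains $k+1$ points that are $\rho r_v$-independent. At each of them, $\Theta$ drops by at most $\va$ between the radii $32r_v$ and $16r_v$. Since $\va r_v\geq\rho^J$, Lemma~\ref{lem:spread} gives $\Theta(x_w,r_w/2)\geq E_0-\eta$ for every child $w$ of $v$. Now let $v'$ be active, and let $\mathcal F$ be a family of pairwise incomparable vertices below $v'$ whose parents are thick. Apply Lemma~\ref{lem:pack} with $R=2r_{v'}$ and radii $r_w/8$. It gives
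\begin{equation}\label{eq:F}
 \sum_{w\in\mathcal F}r_w^k\leq C_2r_{v'}^k,\qquad C_2=16^kC_0.
\end{equation}

The highest thin vertices below an active $v'$ either consist of $v'$ alone or form such a family. In both cases they satisfy \eqref{eq:F}. Let $b_i$ be the sum of $r_v^k$ over the thin vertices with exactly $i$ thin proper ancestors. Then $b_0\leq C_2r_{v_0}^k$ and $b_{i+1}\leq C_1C_2\rho\,b_i$. Fix $\rho$ with $C_1C_2\rho\leq\frac12$. Then $\sum_ib_i\leq2C_2r_{v_0}^k$.

Each vertex has at most $C\rho^{-n}$ children, so this controls the members of $\mathcal G$ with a thin parent. The members with a thick parent satisfy \eqref{eq:F} with $v'=v_0$. This proves \eqref{eq:G}.

\emph{Step 3. Iteration.}
Start with the at most $C\rho^{-n}$ vertices of level one. Repeatedly replace every non-terminal vertex by its family $\mathcal G$. In each round, $E$ drops by at least $\va$ on the vertices that remain non-terminal. So the process stops after a number of rounds depending only on $n$ and $\Lambda$. We are left with terminal vertices that lie above all leaves and satisfy $\sum r_w^k\leq C$. Since $r_w\geq\rho^J$, there are at most $C\rho^{-Jk}$ of them, and hence at most $C\rho^{-Jk}$ leaves.
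\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Let $r\leq\rho$. By \eqref{eq:pointwise}, $\mathcal S_r$ contains both $\Sing(u)\cap B_1$ and $\{x\in B_1:|\nabla u|+e^{u/2}>C/r\}$. Proposition~\ref{prop:cover} therefore gives (2) and the measure bounds in (1).

For rectifiability we may assume $k\geq1$. Let $\mu=\cH^k\llcorner(\Sing(u)\cap B_1)$. By \eqref{eq:unif}, the measure bound applies uniformly to the rescalings $u_{y,t}$. Thus $\mu(B_t(y))\leq Ct^k$ for $y\in B_1$ and $t\leq\rho$. By \eqref{eq:beta} and Fubini's theorem,
\[
 \int\!\!\int_0^\rho\beta_\mu(y,t)^2\frac{\mathrm dt}{t}\dd\mu(y)
 \leq C\int\!\!\int_0^\rho q(y,4t)\frac{\mathrm dt}{t}\dd\mu(y)
 \leq C\int\bigl(\Theta(y,4\rho)+K_1\bigr)\dd\mu(y)<\infty.
\]
So $\Sing(u)\cap B_1$ is rectifiable. By rescaling and covering, so is $\Sing(u)$.

Finally, let $x$ be singular. By Corollary~\ref{cor:point}, $\Theta(x,r)$ is bounded below. So $q(x,r)\to0$ as $r\downarrow0$, by \eqref{eq:drop}. For a radial test function $\chi(|y|)$ that is supported in $B_1$ and constant near $0$, it follows that
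\[
 \int\chi e^{u_{x,r}}=\int\frac{\chi'(|y|)}{|y|}\,y\cdot\nabla u_{x,r}
 \to-2\int\frac{\chi'(|y|)}{|y|}=2s|\mathbb S^{n-1}|\int_0^1\chi(t)t^{s-1}\dd t.
\]
Approximating $\mathbf1_{B_{1/2}}$ from above and below proves (3).
\end{proof}

\section{Consequences for blow-up analysis}\label{sec:blow}

The first part below needs no bound on the Dirichlet energy. The second shows that the defect measure in \cite[Theorem~6.6]{FWWW} always vanishes.

\begin{cor}
Let $u_j$ be stationary weak solutions in $\Omega$.
\begin{enumerate}
\item Suppose that $e^{u_j}\dd x$ converges weakly to a Radon measure $\nu$. Then there is a relatively closed set $\Sigma$ of locally finite $\cH^{n-2}$ measure such that $\limsup_j\sup_Ku_j<\infty$ for every compact $K\subset\Omega\setminus\Sigma$.
\item Suppose that $(u_j)$ is bounded in $H^1_{\rm loc}(\Omega)$. Then a subsequence converges to a stationary weak solution in $W^{1,p}_{\rm loc}(\Omega)$ for every $p<3$.
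\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $\Sigma$ be the set of $x$ such that $\nu(\overline B_{2r}(x))\geq\delta_nr^s$ whenever $B_{2r}(x)\subset\subset\Omega$. It is relatively closed, and it has locally finite $\cH^s$ measure by the Vitali covering lemma. Near any other point, Theorem~\ref{thm:mass} applies on a fixed ball for all large $j$.

(2) By Theorem~\ref{thm:sing}(2), $|\nabla u_j|+e^{u_j/2}$ is locally bounded in $L^p$ for every $p<3$. Hence $(u_j)$ is bounded in $W^{2,5/4}_{\rm loc}$. Along a subsequence, $u_j$ and $\nabla u_j$ converge almost everywhere. By Vitali's theorem, $\nabla u_j$ and $e^{u_j/2}$ converge in $L^p_{\rm loc}$ for every $p<3$. Both \eqref{eq:L} and \eqref{eq:S} then pass to the limit.
\end{proof}

\end{document}
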